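\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sq}{\mathsf{q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
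\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Positive scalar curvature and Einstein fillings]{Positive scalar curvature and Einstein fillings of conformal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of Poincar\'e--Einstein metrics with prescribed conformal infinity. In boundary dimension $4$ and above, positive scalar curvature does not in general guarantee a solution. We prove that a quantitative form of it does. In every dimension, a closed orientable conformal manifold whose Yamabe constant is close to that of the round sphere is the conformal infinity of a negatively curved Einstein manifold. No curvature bound, symmetry, spin structure or condition on the fundamental group is assumed.
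\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about passing from a closed manifold $M^n$ of positive scalar curvature (PSC) to a geometric space of one dimension more. The simplest such spaces are $M\times S^1$ and $M\times[-1,1]$. Kumar and Sen \cite{KS} showed that, for simply connected $4$-manifolds, positive scalar curvature on these products sees only the homeomorphism type of $M$. We study a much more rigid space, which remembers the smooth structure and even the conformal class.

Let $c$ be a conformal class on $M^n$, $n\ge3$. A \emph{Poincar\'e--Einstein filling} of $(M,c)$ is a compact manifold $\overline X$ with boundary $M$, together with a metric $g_+$ on its interior, such that $\Ric_{g_+}=-ng_+$ and $s^2g_+$ extends to a $C^2$ metric on $\overline X$ inducing $c$. Here $s$ is a boundary defining function.

\begin{question}[Existence of fillings]\label{q}
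Which conformal classes of PSC metrics have a Poincar\'e--Einstein filling?
\end{question}

The positivity of a conformal class is measured by its Yamabe constant
\[
Y(M,[g])=\inf_{u\neq0}\frac{\int uL_gu\,dv_g}{\|u\|_p^2},\qquad L_g=-\tfrac{4(n-1)}{n-2}\Delta+R_g,\qquad p=\tfrac{2n}{n-2}.
\]
Let $g_0$ be the unit round metric on $S^n$, $\omega$ its volume and $R_0=n(n-1)$. By Aubin and Schoen \cite{Aub,Sch}, $Y(M,c)\le Y_n:=R_0\omega^{2/n}$, with equality only for the round sphere.

\subsection{Known fillings and obstructions}
Graham and Lee \cite{GL} filled all conformal classes that are close to the round one in a H\"older norm. Biquard \cite{Biq} and Lee \cite{Lee} extended this to perturbations of other nondegenerate fillings. For $n=3$ there has recently been global progress: Mazurowski, Wang, Yao and Zhou \cite{MWYZ} fill positive conformal classes on $S^3$, equivariantly for cyclic groups; see also \cite{Lor}. For $n\ge4$, the existence results known to us rest on perturbation, gluing or symmetry.

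\begin{example*}[Positivity is not enough]
The manifold $\mathbf{CP}^2$ is PSC and does not bound. Gursky and Han \cite{GH} found infinitely many positive conformal classes on $S^7$ with no filling on the ball.
\end{example*}

Li, Qing and Shi \cite{LQS} proved that if $Y(M,c)$ is close to $Y_n$, then any filling has curvature close to $-1$. Compactness results under this hypothesis, for boundary metrics in a compact family, are in \cite{CGJQ}. These theorems assume that a filling is given. We show that one exists.

\subsection{Statements of main results}

\begin{theorema}[Existence of Einstein fillings]\label{A}
For every $n\ge3$ and $\kappa>0$ there is $\varepsilon>0$ with the following property. Let $M^n$ be closed, connected and orientable, and let $c$ be a smooth conformal class with
\[
Y(M,c)>Y_n-\varepsilon .
\]
Then $(M,c)$ has a Poincar\'e--Einstein filling with sectional curvatures in $[-1-\kappa,-1+\kappa]$.
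\end{theorema}

The manifold $\overline X$ is produced by the proof. In the simply connected case it can be identified.

\begin{theorema}[Filling by the ball]\label{B}
If $M$ is simply connected and $\kappa<1$, the filling in Theorem \ref{A} is diffeomorphic to the closed ball. In particular, every conformal class on $S^n$ with Yamabe constant greater than $Y_n-\varepsilon(n)$ is the conformal infinity of an Einstein metric on the ball.
\end{theorema}

As $Y$ is continuous in the $C^2$ topology, this contains the existence theorem of Graham and Lee for smooth data and $n\geq3$. The hypothesis is far from perturbative.

\begin{example*}
By Kobayashi's construction \cite{Kob}, the condition $Y>Y_n-\varepsilon$ is preserved by connected sums with thin necks. It therefore holds on infinitely many manifolds. For $n\ge4$ it also holds for conformal classes on $S^n$ whose Weyl tensor has arbitrarily large $L^{n/2}$ norm.
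\end{example*}

\begin{remark}
Theorem \ref{A} answers Question \ref{q} only near the top of the range of $Y$. The constant $\varepsilon$ comes from a compactness argument and is not explicit, and we do not prove uniqueness of the filling. Our one recent input is the cube inequality in all dimensions, Theorem \ref{cube}. For $n\le6$ only its classical case is needed.
\end{remark}

\subsection{Idea of proof}
Hyperbolic space is the space of round metrics in the conformal class of the sphere. We build $X$ as the space of \emph{almost} round metrics in $c$. Such a metric is close to $g_0$ in $H^1$ away from a set of small capacity, inside which nothing is assumed. Discarding small sets is familiar from stability for the positive mass theorem \cite{DS,WZh}.

The first step is an improvement of flatness, in the manner of De Giorgi. An almost round metric can be moved by a M\"obius transformation, at the price of a larger error. If $Y$ is almost maximal, the error can be made small again. The discarded set is controlled by a spectral width inequality on a band that contains the cone over $M$. This inequality is a non-spin analogue of the estimates for Callias operators (compare \cite{CZ}). We derive it from the Schoen--Yau identity for Jang graphs \cite{SY}, written for Perelman's weighted scalar curvature \cite{Per}. Successive graph deformations are also used in \cite{OAI}, and weighted graphs in \cite{WZ}.

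In the second step we view almost round metrics as half-densities, as in \cite{BCG}. They form a subset of a Hilbert space that is locally close to a copy of $\HH^{n+1}$. Smoothing it as in \cite{FMN} gives an almost hyperbolic manifold with conformal infinity $c$.

The last step solves the Einstein equation. Uniform pinching is not enough for this, because the linearized operator is not invertible on bounded tensors. The same difficulty is met in \cite{FP,HJ}, where integral bounds on the error are used. We show that, seen from any point, our error decays exponentially \emph{on average} over large spheres. The error can then serve as its own weight.

\subsection{Outline of paper}
Section 2 proves the spectral width inequality and its stable form. Section 3 studies almost round metrics; its main results are Propositions \ref{decay} and \ref{improve}. Section 4 proves Theorems \ref{A} and \ref{B}.

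Throughout, $\zeta$ is a smooth nonincreasing function with $\zeta=1$ on $(-\infty,\frac12]$, $\zeta=0$ on $[1,\infty)$ and $|\zeta'|\le3$.

\section{Graphs and a spectral width inequality}

\subsection{Background}
Let $(Z^d,g)$ be closed and oriented, and let $m=\varphi^2dv_g=e^{-\phi}dv_g$ be a smooth positive measure. The weighted scalar curvature is
\[
R_m(g)=R_g-4\varphi^{-1}\Delta\varphi=R_g+2\Delta\phi-|\nabla\phi|^2 .
\]
We will vary $g$ and keep $m$ fixed. Integration by parts gives
\begin{equation}\label{ground}
\int\big(4|\nabla(u\varphi)|^2+R_g(u\varphi)^2\big)dv_g=\int\big(4|\nabla u|^2+R_m(g)u^2\big)dm .
\end{equation}
Let $V$ be continuous and let $\lambda$ be the lowest eigenvalue of $-4\Delta+R_g+V$. Taking for $\varphi$ the ground state of a smooth approximation of $V$, we can make $R_m(g)+V$ uniformly as close to $\lambda$ as we wish.

\begin{theorem}[Cube inequality]\label{cube}
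Let $U\subset Z$ be a compact domain and $f:Z\to\RR^d$ a smooth map with $|\nabla f_a|\le1$ for all $a$. Suppose that $f(\partial U)$ misses $[-\ell,\ell]^d$ and that $\deg(f,U,0)\ne0$. Then $R_m(g)\le C_d\ell^{-2}$ somewhere in $U\cap f^{-1}([-\ell,\ell]^d)$.
\end{theorem}

This inequality is due to Gromov \cite{Gro}, whose $\mu$-bubble argument applies for $d\le7$. In all dimensions it is \cite[Theorem B]{BZ}, with base a point and $\lambda=0$. One applies that theorem to a truncation of $f$, on a smooth domain lying between the preimages of $[-\ell/2,\ell/2]^d$ and $[-\ell,\ell]^d$.

\subsection{Graphs of prescribed mean curvature}
For a function $f$ on $Z$ put
\[
\tilde g=g+df^2,\quad W=\sqrt{1+|\nabla f|^2},\quad T=\nabla f/W,\quad \Theta=e^{\phi}\dv(e^{-\phi}T).
\]
Let $A=\nabla^2f/W$ be the second fundamental form of the graph. For any function $u$ we have $|du|^2_{\tilde g}=|\nabla u|^2-\langle T,\nabla u\rangle^2$. In particular $|df|_{\tilde g}\le1$.

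\begin{lemma}[Graph identity]\label{graph}
We have
\begin{equation}\label{id}
R_m(\tilde g)=R_m(g)+|A|_{\tilde g}^2+|d\log W|_{\tilde g}^2+\Theta^2+2\langle T,\nabla\Theta\rangle .
\end{equation}
For $\tau>0$ and smooth $\Psi$, the equation $\Theta=\tau f-\Psi$ has a smooth solution, and $|\tau f|\le\sup|\Psi|$.
\end{lemma}

\begin{proof}
Give $Z\times\RR$ the weight $e^{-\phi}$. Let $\nu$ be the downward normal of the graph, $\Delta_\phi$ its weighted Laplacian, and $\Ric_\phi=\Ric+\nabla^2\phi$. Invariance under vertical translation shows that $u=1/W$ satisfies
\begin{equation}\label{jac}
u^{-1}\Delta_\phi u+|A|^2+\Ric_\phi(\nu,\nu)+\langle T,\nabla\Theta\rangle=0 .
\end{equation}
Let $m'=e^{-\phi}dv_{\tilde g}$. The Gauss equation reads
\[
R_m(g)=R_{m'}(\tilde g)+2\Ric_\phi(\nu,\nu)+|A|^2-\Theta^2 .
\]
Since $m=um'$, we also have $R_m(\tilde g)=R_{m'}(\tilde g)-2u^{-1}\Delta_\phi u+|d\log u|^2_{\tilde g}$. These three formulas give \eqref{id}.

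The bound on $\tau f$ is the maximum principle. At a maximum of $W$, \eqref{jac} gives $\tau|\nabla f|^2/W\le|\Ric_\phi|+|\nabla\Psi|$, which bounds the gradient. Existence follows by the continuity method applied to $t\Psi$, $0\le t\le1$.
\end{proof}

\subsection{The inequality and its stable form}
For a smooth vector valued map $H=(H_a)$ on a closed manifold, put
\[
V(g,H)=|H|^2-2\sum_a|dH_a|_g ,
\]
and let $\lambda(g,H)$ be the lowest eigenvalue of $-4\Delta+R_g+V(g,H)$. The model is the identity map of $\RR^d$, for which this eigenvalue is $0$.

\begin{proposition}[Spectral width inequality]\label{spec}
Let $H:Z\to\RR^d$ satisfy $|\nabla H_a|\le K$. Let $U$ be a compact domain with $|H|\ge\Lambda$ on $\partial U$ and $\deg(H,U,0)\neq0$. If $\mu>0$ and $\Lambda^2>16dK\log(1+4K/\mu)$, then $\lambda(g,H)\le2d\mu$.
\end{proposition}

\begin{proof}
Suppose not, and choose $m$ with $R_m(g)+V(g,H)>2d\mu$. Put $t_0=\Lambda/(4\sqrt d)$. The odd solution of $2Kb'=\mu+2tb+b^2$ has $b(t_0)\ge\mu t_0/2K$. It then blows up within a further time
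\[
\int_{b(t_0)}^\infty\frac{2K\,db}{b(2t_0+b)}\le\frac K{t_0}\log\Big(1+\frac{4K}\mu\Big)<t_0 .
\]
Multiply the right side of the equation by $\zeta(|b|/2N)$. For every $N$ this gives a smooth odd nondecreasing $b$ with $b(2t_0)\ge N$. The function $\Psi_a=H_a+b(H_a)$ satisfies
\[
\Psi_a^2-2|\nabla\Psi_a|\ge H_a^2-2|\nabla H_a|-\mu .
\]

Fix $\ell$. Starting from $g^{(0)}=g$, define $g^{(a)}=g^{(a-1)}+df_a^2$, where $f_a$ solves $\Theta=\tau f_a-\Psi_a$ with respect to $g^{(a-1)}$. At each step we choose first $N$ and then $\tau$, as follows.

Choose a small $r$ such that $H_a\ge2t_0$ on the $r$-ball about each point $x$ with $H_a(x)\ge4t_0$. On this ball the function $\underline f=\tau^{-1}+\log(1-\dist(x,\cdot)^2/r^2)$ has $\Theta\ge-C$, with $C$ independent of $x$, $\tau$ and $N$. At a maximum of $\underline f-f_a$ we get $-C\le\tau f_a-N$. If $N\ge C+1$, then $f_a\ge\underline f$ at that point, hence on the ball, and so $f_a(x)\ge1/\tau$. Likewise $f_a\le-1/\tau$ where $H_a\le-4t_0$. Now take $\tau<1/\ell$ so small that $\Theta^2\ge\Psi_a^2-\mu$ where $|f_a|\le\ell$.

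Gradients decrease when the metric increases. So $|df_a|_{g^{(d)}}\le1$, and \eqref{id} gives
\[
R_m(g^{(d)})\ge R_m(g)+V(g,H)-2d\mu\quad\text{on }f^{-1}([-\ell,\ell]^d).
\]
At each point of $\partial U$ some $|H_a|$ is at least $4t_0$. There $|f_a|>\ell$ and $f_a$ has the sign of $H_a$. Thus $f$ has the same degree as $H$. For large $\ell$ this contradicts Theorem \ref{cube}.
\end{proof}

When equality almost holds, the same identity produces almost linear functions. Put
\begin{gather*}
\fb=\min\Big\{1,\sum_{a,b}\big(\langle\nabla H_a,\nabla H_b\rangle-\delta_{ab}\big)^2\Big\},\\
\cQ(w)=\int 4|\nabla w|^2+\big(R_g+V(g,H)-\fb\big)w^2 .
\end{gather*}

\begin{proposition}[Stable form]\label{stab}
Let $|\nabla H_a|\le K-1$ and $\deg(H,U,0)\ne0$. Let $|H|\le\Lambda$ on $Z$, with equality on $\partial U$. Suppose that $0<\mu\le\mu_0(d)$, that $\Lambda^2>64dK\log(1+4K/\mu)$, and that $\cQ\ge-\mu\|\cdot\|_2^2$. Then for each $a$ there are smooth functions $f$ and $w\ge0$ with $\|w\|_2=1$, $|\nabla f|\le7$ on $\supp w$, and
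\[
\cQ(w)+\int\big(|\nabla^2f|^2+\min\{1,|\nabla f-\nabla H_a|^2\}\big)w^2\le C_d\,\mu .
\]
\end{proposition}

\begin{proof}
Let $a=1$. By Proposition \ref{spec}, the lowest eigenvalue of $\cQ$ lies in $[-\mu,2d\mu]$. So we can choose $m=\varphi^2dv_g$ with $|R_m(g)+V(g,H)-\fb|\le C\mu$. Solve
\[
\Theta=\tfrac{\sqrt3}2\mu f-\tfrac12H_1,\qquad\text{and put}\qquad \tilde H_1=\tfrac{\sqrt3}2H_1+\tfrac12\mu f .
\]
Let $\tilde H_b=H_b$ for $b>1$. Since $|\mu f|\le\Lambda/\sqrt3$, we have $|\tilde H-H|\le\Lambda/2$. Proposition \ref{spec} therefore gives $\lambda(\tilde g,\tilde H)\le2d\mu$.

Write $n_b=|\nabla H_b|$ and $t_b=\langle T,\nabla H_b\rangle$. As $\Theta^2+\tilde H_1^2\ge H_1^2$, identity \eqref{id} yields
\[
R_m(\tilde g)+V(\tilde g,\tilde H)\ge|A|_{\tilde g}^2+|d\log W|_{\tilde g}^2+D+\fb-C\mu,
\]
where
\[
D=2n_1-t_1-\sqrt{3(n_1^2-t_1^2)}+2\sum_{b>1}\Big(n_b-\sqrt{n_b^2-t_b^2}\Big)\ge0 .
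\]
Where the $n_b$ are nonzero, $D\ge(t_1-n_1/2)^2/n_1+\sum_{b>1}t_b^2/n_b$. Consider the set where $D+\fb$ is below a small constant. There the $\nabla H_b$ are almost orthonormal, so $|T-\frac12\nabla H_1|^2\le C(D+\fb)$. Hence $W\le2$ and $|\sqrt3\,\nabla f-\nabla H_1|^2\le C(D+\fb)$ on that set.

By \eqref{ground} for $\tilde g$, there is a smooth $u\ge0$ with $\int u^2dm=1$ and
\[
\int\Big(|du|_{\tilde g}^2+\big(|A|_{\tilde g}^2+|d\log W|_{\tilde g}^2+D+\fb\big)u^2\Big)dm\le C\mu .
\]
Put $u_1=\zeta(W/4)u$. On its support $g$ and $\tilde g$ are comparable. So $\int|\nabla u_1|^2dm\le C\mu$ and $\int u_1^2dm\ge1-C\mu$. By \eqref{ground} for $g$, the functions $\sqrt3f$ and $w=u_1\varphi/\|u_1\varphi\|_2$ have the required properties.
\end{proof}

\section{Almost round metrics}

All manifolds $M^n$ are now closed, connected and oriented. Recall that $u^{p-2}g$ has volume form $u^pdv_g$ and scalar curvature $u^{1-p}L_gu$.

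\subsection{Preliminaries on charts}
For a map $\Phi$ from an open subset of $(M,g)$ to $S^n\subset\RR^{n+1}$, write $\bar g=\Phi^*g_0$ and $h=g-\bar g$.

\begin{definition}[Charts]
Let $\chi:M\to[0,1]$ be smooth, and let $\Phi$ be smooth near $\supp\chi$. Put $B=\{\chi<1\}$ and $e=|\nabla h|+|\nabla\chi|$. In integrals, $h$ and $e$ are taken to be zero where $\chi=0$. The pair $(\chi,\Phi)$ is a \emph{$\delta$-chart} if $|h|\le\frac14$ on $\supp\chi$ and
\[
\|h\|_2^2+\|e\|_2^2\le\delta^2,\qquad\vol(B)\le\delta^p,\qquad\|eu\|_2^2\le300\|u\|_{H^1}^2\ \text{ for all }u .
\]
A metric is \emph{normalized} if $|R_g-R_0|\le1$ and $\vol(g)\le\frac32\omega$.
\end{definition}

\begin{definition}[Bubble sequences]
A sequence $(M_i,g_i)$ is \emph{controlled} if $Y(M_i,[g_i])\ge Y_n/2$, $\vol(g_i)\le\frac32\omega$ and $C^{-1}\le R_{g_i}\le C$. It is a \emph{bubble sequence of rate} $\delta_i\to0$ if it is also equipped with $C\delta_i$-charts.
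\end{definition}

We drop the index $i$, take it large, and pass to subsequences freely. Constants $C$ are independent of $i$, and $C_n$ depends only on $n$. In a bubble sequence we allow the constants $\frac14$ and $300$ to be exceeded by $o(1)$; this affects no estimate.

A controlled sequence satisfies $\|u\|_p\le C\|u\|_{H^1}$, and so $\vol(g)\ge1/C$. Put $\beta=2/(n-2)$. For a bubble sequence, H\"older's inequality gives $\|u\|_{L^2(B)}\le C\delta^\beta\|u\|_{H^1}$, and therefore
\begin{equation}\label{holes}
\begin{gathered}
\int_B(1+e)\le C\delta^{2+\beta},\qquad\int_B(1+e)|u|\le C\delta^{1+\beta}\|u\|_{H^1},\\
\int_B(1+e)u^2\le C\delta^\beta\|u\|_{H^1}^2 .
\end{gathered}
\end{equation}

\begin{lemma}[Cutting]\label{cut}
Suppose $\|u\|_p\le C_0\|u\|_{H^1}$ on $(M,g)$. Let $\chi_0:M\to[0,1]$ be smooth, let $\Phi$ be smooth near $\supp\chi_0$, and suppose
\[
\|1-\chi_0\|_{H^1}+\|\chi_0(|h|+|\nabla h|)\|_2\le\delta .
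\]
Then $(\chi,\Phi)$ is a $C(n,C_0)\delta$-chart for some $\chi$.
\end{lemma}

\begin{proof}
Put $\chi_1=\zeta(2-2\chi_0)\zeta(16|h|^2)$. The Sobolev inequality for $1-\chi_0$ and for $\chi_0\min\{|h|,1\}$ gives $\vol\{\chi_1<1\}\le C\delta^p$. Choose a smooth $E\ge0$ with $E\ge(|\nabla h|+|\nabla\chi_1|)^2$ on $\supp\chi_1$ and $\int E\le C\delta^2$. Solve $(1-\Delta)v=E$ and put $\chi=\chi_1\zeta(v)$.

Testing the equation with $\min\{v,1\}$ gives $\|\min\{v,1\}\|_{H^1}\le C\delta$. This bounds $\|e\|_2$ and $\vol(B)$. For $\varphi=\sqrt{1+v}$, the inequality $\int(-\Delta\varphi/\varphi)u^2\le\int|\nabla u|^2$ implies
\[
\int\Big(\frac{E}{2(1+v)}+\frac{|\nabla v|^2}{4(1+v)^2}\Big)u^2\le\|u\|_{H^1}^2 .
\]
On $\supp\chi$ we have $v\le1$ and $e^2\le2E+18|\nabla v|^2$. The last condition in the definition follows.
\end{proof}

For a function or covariant tensor $\psi$ on $S^n$, write $\hat\psi=\chi\,\Phi^*\psi$.

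\begin{lemma}[Passing to the sphere]\label{trans}
For a bubble sequence, $\int\chi\,dv_{\bar g}=\omega+o(\delta^2)$. There is a set $G\subset\{\chi=1\}$ on which $\Phi$ is injective, such that $M\setminus G$ and $S^n\setminus\Phi(G)$ have volume $o(\delta^2)$.

Identify $G$ with $\Phi(G)$. If $\|u\|_{H^1}\le C$, then along a subsequence there is $u_\infty\in H^1(S^n)$ with $u1_G\to u_\infty$ strongly and $(\nabla u)1_G\to\nabla u_\infty$ weakly in $L^2$.
\end{lemma}

\begin{proof}
Since $\Phi$ is a local diffeomorphism near $\supp\chi$, we may define $\Phi_*u(y)=\sum_{\Phi(x)=y}\chi(x)u(x)$. Let $N=\Phi_*1$. By \eqref{holes}, $\|\nabla N\|_1=o(\delta^2)$. So $N$ is within $o(\delta^2)$ of its mean in $L^1$. Off a set of volume $O(\delta^p)$, $N$ takes integer values. Its mean is $\vol(g)/\omega+o(1)$, which lies between $1/C$ and $\frac32+o(1)$. Hence $\|N-1\|_1=o(\delta^2)$, and we may take $G=\{\chi=1,\ N\circ\Phi=1\}$.

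The functions $\Phi_*u$ are bounded in $W^{1,1}$, so they subconverge in $L^1$. On $G$ they agree with $u$, together with their differentials. On the complement of $\Phi(G)$ their $W^{1,1}$ norm tends to zero. The bounds on $\|u\|_p$ and $\|\nabla u\|_2$ give the rest.
\end{proof}

We write $u\rightharpoonup u_\infty$ in this situation. Since $h\to0$ in measure, $L^2$ norms converge and Dirichlet energies are lower semicontinuous. Arguing by contradiction, bubble sequences satisfy a uniform Poincar\'e inequality. Applying the lemma to components, we may assume
\[
\chi h/\delta\rightharpoonup\dot h\in H^1(S^n).
\]
Expanding $dv_{\bar g}$ in terms of $dv_g$ gives
\begin{equation}\label{vol}
\int\chi\tr_gh\,dv_g=2(\vol(g)-\omega)+O(\|h\|_2^2)+o(\delta^2).
\end{equation}

For $|h|\le\frac12$, the formula for scalar curvature relative to the round metric $\bar g$ has the form
\begin{equation}\label{exp}
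\begin{gathered}
(R_g-R_0)\,dv_g=\big(\dv_{\bar g}\mathsf X(h)+\mathsf Z(h)\big)dv_{\bar g},\\
\mathsf X(h)=a_1(h)*\bar\nabla h,\qquad \mathsf Z(h)=a_2(h)*\bar\nabla h*\bar\nabla h+a_3(h).
\end{gathered}
\end{equation}
Here the $a_j$ are universal smooth functions, and $a_3(h)=-(n-1)\tr h+O(|h|^2)$. Consequently
\begin{equation}\label{weak}
\Big|\int(R_g-R_0)\chi u\,dv_g\Big|\le C_n\int e|\nabla u|+e^2|u|+|h||u| .
\end{equation}
With \eqref{holes} this gives $\|R_g-R_0\|_{H^{-1}}=O(\delta)$. Also by \eqref{exp}, $\delta^{-1}\int(R_g-R_0)\hat\psi\to\langle R'(\dot h),\psi\rangle$ for smooth $\psi$, where $R'$ is the linearized scalar curvature at $g_0$.

\subsection{Changing the conformal factor}

\begin{lemma}\label{unif}
On a controlled sequence, if $|\Delta v|\le C$ and $v\to0$ in measure, then $v\to0$ uniformly.
\end{lemma}

\begin{proof}
Let $A_t=\{v>t\}$, where $t>0$. Test with $(v-t)_+$ and use the Sobolev inequality, absorbing its lower order term since $\vol(A_t)$ is small. This gives $\vol(A_{t'})\le C(t'-t)^{-p}\vol(A_t)^{p-1}$ for $t'>t$. Stampacchia's iteration yields $\sup v\le t+C\vol(A_t)^{2/n}$. The same holds for $-v$.
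\end{proof}

Let $\mathscr H$ be the Hilbert space of square integrable half-densities on $M$, and put $\rho_g=\sqrt{dv_g}\in\mathscr H$. Let $\|\cdot\|_*$ be the norm dual to the energy norm $(\int uL_gu)^{1/2}$.

\begin{lemma}[Normalizing a metric]\label{regauge}
Let $g$ be a sequence of metrics with $Y\ge Y_n/2$, $\vol(g)\to\omega$ and $C^{-1}\le L_g^{-1}1\le C$. Let $\chi_0$ and $\Phi$ be smooth as in Lemma \ref{cut}, with $|h|\le C_n$ on $\supp\chi_0$ and
\[
\cE:=\|R_g-R_0\|_*+\|1-\chi_0\|_{H^1}+\|\chi_0(|h|+|\nabla h|)\|_2\to0 .
\]
Then some normalized $g'\in[g]$, uniformly equivalent to $g$, has a $C_n\cE$-chart with map $\Phi$, and $\|\rho_{g'}-\rho_g\|\le C_n\cE$.
\end{lemma}

\begin{proof}
Put $u_1=L_g^{-1}R_0$, $u_2=L_g^{-1}(R_0u_1^{p-1})$ and $g'=u_2^{p-2}g$. Since $L_g^{-1}$ preserves positivity, $u_1$ and $u_2$ are bounded above and below. The energy norm of $u_1-1$ is at most $\cE$. By the Yamabe and H\"older inequalities, that of $u_2-u_1$ is at most $C_n\|u_1-1\|_p\le C_n\cE$. This bounds $\|\rho_{g'}-\rho_g\|$.

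The metrics $u_1^{p-2}g$ are controlled, and Lemma \ref{unif} applies in them to $u_2/u_1-1$. Hence $R_{g'}=R_0(u_1/u_2)^{p-1}\to R_0$ uniformly. By conformal covariance, $v=1/u_2-1$ satisfies $\|v\|_{H^1(g')}\le C_n\cE$. On the support of $\chi_0\zeta(4v^2)$, the metrics $g$ and $g'$ are $C_n$-equivalent, and $h'=g'-\bar g$ satisfies
\[
|h'|+|\nabla'h'|\le C_n(|h|+|\nabla h|+|v|+|\nabla v|).
\]
Apply Lemma \ref{cut} to $g'$ with this cutoff.
\end{proof}

\begin{lemma}[Gauge fixing]\label{gauge}
Given a bubble sequence, there is a normalized bubble sequence $(u^{p-2}g,\chi',\Phi')$ of the same rate with the following properties. The functions $u-1$, $\Phi'-\Phi$ and $R-R_0$ tend to zero uniformly, $\|R-R_0\|_2=o(\delta)$, and the new limit $\dot h$ is transverse and traceless (TT).
\end{lemma}

\begin{proof}
Fix $0<\theta<1$. By the decomposition of symmetric tensors \cite[Chapter 4]{Bes},
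\[
\dot h=-(p-2)\psi g_0+\mathcal L_\xi g_0+k+\mathfrak r .
\]
Here $k$ is the TT part of $\dot h$, the function $\psi$ and the vector field $\xi$ are smooth, and $\|\mathfrak r\|_{H^1}\le\theta$. All four terms are bounded in $H^1$ independently of $\theta$. Put
\[
u=L_g^{-1}\big(R_0(1+\delta\hat\psi)^{p-1}\big),\qquad\Phi'=\exp(\delta\xi)\circ\Phi .
\]
By the maximum principle $u$ is bounded above and below. Also $\|u-1\|_{H^1}=O(\delta)$, so $u\to1$ uniformly by Lemma \ref{unif}. The limit $\dot u$ of $(u-1)/\delta$ solves
\[
L_{g_0}\dot u=(p-1)R_0\psi-R'(\dot h)=L_{g_0}\psi-R'(\mathfrak r).
\]
Thus $\|\dot u-\psi\|_{H^1}\le C\theta$. The new scalar curvature is $R_0((1+\delta\hat\psi)/u)^{p-1}$, which is within $C\theta\delta$ of $R_0$ in $L^2$. The new limit tensor is $k+\mathfrak r+(p-2)(\dot u-\psi)g_0$. For large $i$, Lemma \ref{cut} gives $C\delta$-charts with $C$ independent of $\theta$. Let $\theta\to0$ along a diagonal sequence.
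\end{proof}

\subsection{M\"obius moves}
View $\HH^{n+1}$ as the unit ball. For $z\in\HH^{n+1}$ and $x\in S^n$ put
\[
\phi_z(x)=\Big(\frac{1-|z|^2}{|x-z|^2}\Big)^{\frac{n-2}2},\qquad P_z=\phi_z^{p/2},\qquad K_z=\phi_z^2+|\nabla\phi_z|^2+\phi_z^p .
\]
Let $\gamma_z$ be M\"obius transformations, continuous in $z$, with $\gamma_0=\mathrm{id}$ and $\gamma_z^*g_0=\phi_z^{p-2}g_0$.

The set $\cM=\{P_z\}\subset L^2(S^n)$ is an orbit of the unitary action of the M\"obius group on half-densities. The product $\langle P_z,P_{z'}\rangle$ is a positive function of $\dist(z,z')$ that tends to zero at infinity. So $\cM$ is a smooth homogeneous embedded submanifold with a uniform tubular neighborhood. Its induced metric is a constant multiple of the hyperbolic metric.

For a bubble sequence, shrink $G$ slightly so that its complement has positive volume. Pullback of half-densities from $\Phi(G)$ to $G$ then extends to a linear isometric embedding $J:L^2(S^n)\to\mathscr H$. Put $\cM_g=J\cM$. Locally uniformly in $z$,
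\[
JP_z=\hat P_z\,\rho_g+O(\delta).
\]

\begin{lemma}[Moving a chart]\label{move}
Take a normalized bubble sequence, and let $z$ stay in a compact set. Put
\[
\cE_z^2=\int e^2\,\phi_z^2\circ\Phi+|h|^2K_z\circ\Phi .
\]
Some normalized $g_z\in[g]$, uniformly equivalent to $g$, has a $(C_n\cE_z+o(\delta))$-chart with map $\gamma_z\circ\Phi$, and $\rho_{g_z}=JP_z+O(\delta)$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_z\circ\Phi$ and $u=\chi\phi+(1-\chi)\min\phi_z$. We apply Lemma \ref{regauge} to $u^{p-2}g$, with cutoff $\chi_0=\zeta(2-2\chi)$ and map $\gamma_z\circ\Phi$. The bounds on $L^{-1}1$ follow from the maximum principle.

On $\supp\chi_0$ we have $\phi/2\le u\le\phi$, and off $B$ the new error tensor is $\phi^{p-2}h$. The conformal change weights squared terms of order zero by $u^p$ and those of order one by $u^2$. It alters the connection by $O(|\nabla\log u|)$. Bounded terms supported in $B$ have $L^2$ norm $o(\delta)$. So the last two terms of $\cE$ are at most $C_n\cE_z+o(\delta)$.

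The first term is comparable to $\|L_gu-R_0u^{p-1}\|_{H^{-1}(g)}$. Pair this expression with $v$, and subtract the equation $L_{\bar g}\phi=R_0\phi^{p-1}$ paired with $\chi v\,dv_{\bar g}$. By \eqref{holes} and \eqref{weak}, what remains is at most $o(\delta)\|v\|_{H^1}$ plus
\[
C_n\int\big(e\phi+|h||\nabla\phi|\big)|\nabla v|+\big(e|\nabla\phi|+e^2\phi+|h|\phi+|h|\phi^{p-1}\big)|v| .
\]
On $\{\chi>0\}$, each of $ev$, $\phi^{p/2-1}v$ and $v\nabla\log\phi$ has $L^2$ norm at most $C_n\|v\|_{H^1}$ for large $i$. The first bound is part of the definition of a chart, and the second is H\"older's inequality. The third follows from Lemma \ref{trans} and Hardy's inequality on $S^n$, since $|\nabla\log\phi_z|\le C_n/\dist(\cdot,z/|z|)$. Cauchy--Schwarz completes the proof.
\end{proof}

The constant $C_n$ above does not depend on $z$. This gives the estimate that will let us solve the Einstein equation. Let $S_T\subset\HH^{n+1}$ be the sphere of radius $T$ about $0$.

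\begin{proposition}[Decay on average]\label{decay}
Take a normalized bubble sequence with $\delta$-charts, and fix $r>0$. Let $\eta(z)$ be the infimum of those $\eta$ for which some normalized $g'\in[g]$ with $\|\rho_{g'}-JP_z\|<r$ has an $\eta$-chart. Then for every $T\ge1$,
\[
\limsup_{i\to\infty}\ \delta^{-1}\avg_{z\in S_T}\eta(z)\le C_n\exp\Big(-\frac T{2n+2}\Big).
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be a weak limit of the pushforwards of $\delta^{-2}e^2dv_g$ under $\Phi$. Its mass is at most $1$, and $\|\dot h\|_{H^1}\le C_n$. Put $s=\exp(-T)$ and $t=s^{1/(2n+2)}$. Mollifying at scale $t$, write $\dot h=h^\flat+h^\sharp$ with $\|h^\sharp\|_2\le C_nt$ and $\|h^\flat\|_{C^1}\le C_nt^{-n}$.

Fix $z\in S_T$ and let $\hat z=z/|z|$. Choose a vector field $\xi$ with $\mathcal L_\xi g_0=h^\flat$ at $\hat z$ and $\|\xi\|_{C^2}\le C_nt^{-n}$. Lemma \ref{move}, applied to the charts $(\chi,\exp(\delta\xi)\circ\Phi)$, bounds $\limsup\eta(z)^2/\delta^2$ by $C_n$ times
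\[
\int\phi_z^2\,d\sigma+\int K_z|h^\sharp|^2+t^{-2n}\int\big(\phi_z^2+K_z\dist(\cdot,\hat z)^2\big).
\]
The formula for $\phi_z$ gives
\[
\int K_z\le C_n,\qquad K_z\dist(\cdot,\hat z)^2\le C_n\phi_z^2,\qquad\int\phi_z^2\le C_ns .
\]
For $z\in S_T$, both $\phi_z(x)$ and $K_z(x)$ depend only on $\dist(x,\hat z)$. So their averages in $z$ equal their averages in $x$. The average of our bound is therefore at most $C_n(s+t^2+t^{-2n}s)\le C_nt^2$. By Lemma \ref{move}, $\eta/\delta$ is bounded on $S_T$, and Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}[Comparing two charts]\label{compare}
Let $g$ and $g'\in[g]$ be normalized bubble sequences of rate $\delta$. Suppose $Y\to Y_n$ and $\langle\rho_g,\rho_{g'}\rangle\ge1/C$. Then $\dist(\rho_{g'},\cM_g)=O(\delta)$.
\end{lemma}

\begin{proof}
Write $g'=u^{p-2}g$. Then $\int u^p\to\omega$ and $\int uL_gu\to R_0\omega$. So $u\rightharpoonup u_\infty$, and $u_\infty\ne0$ because $\int u^{p/2}\ge1/C$. Let smooth functions $\psi=\psi_i$ tend to $u_\infty$ in $H^1(S^n)$ sufficiently slowly. Up to $o(1)$, the energy of $u$ is the sum of those of $u_\infty$ and $u-\hat\psi$. By the Brezis--Lieb lemma the same holds for the integrals of the $p$-th powers.

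Put $x=\|u_\infty\|_p^p/\omega$. The Yamabe inequalities on $S^n$ and on $M$ give $1\ge x^{2/p}+(1-x)^{2/p}$. Hence $x=1$, $\|u-\hat\psi\|_{H^1}\to0$, and $u_\infty$ is an extremal on the sphere. So $u_\infty=\phi_z$ for some $z$.

Let $JP_z$ now be the point of $\cM_g$ nearest to $\rho_{g'}$, and replace $g$ by $g_z$. Since $(P_{z'}\circ\gamma_z)P_z\in\cM$, this moves bounded parts of $\cM_g$ by $O(\delta)$. We may thus assume that $D=\|u-1\|_{H^1}\to0$ and
\begin{equation}\label{near}
\|\rho_{g'}-\rho_g\|\le\dist(\rho_{g'},\cM_g)+O(\delta).
\end{equation}
It suffices to show $D=O(\delta)$. Suppose $D/\delta\to\infty$, and let $(u-1)/D\rightharpoonup v$. The $H^{-1}$ bounds on $R_g-R_0$ and $R_{g'}-R_0$, with conformal covariance, give
\[
L_g(u-1)=R_0(u^{p-1}-1)+O(\delta)\quad\text{in }H^{-1}.
\]
Testing with $u-1$ shows that $v\ne0$. In the limit $\Delta v=-nv$, so $v$ is a linear function, and is tangent to $\cM$ at $P_0$. Moreover $\rho_{g'}-\rho_g=\frac p2D\,Jv+o(D)$. So the left side of \eqref{near} is comparable to $D$ and the right side is $o(D)$, a contradiction.
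\end{proof}

\subsection{Improving a chart}
Proposition \ref{spec} requires a degree, but $\Phi$ is not defined on all of $M$. The following notion takes its place.

\begin{definition}[Essential charts]
A pair $(g,H)$ with $H:M\to\RR^{n+1}$ is \emph{gapped} if $\lambda(g,H)>0$. Put $\Lambda_0=100(n+1)$. A chart is \emph{essential} if there are a metric $g_1$ and a map $\Psi:M\to S^n$ of nonzero degree such that, for all large $\Lambda$, the pair $(g,\Lambda_0\chi\Phi)$ is joined to $(g_1,\Lambda\Psi)$ by a path of gapped pairs.
\end{definition}

\begin{lemma}[Essential charts persist]\label{gap}
\leavevmode
\begin{enumerate}
\item On a controlled sequence, let $F:M\to\RR^{n+1}$ satisfy $\|u\nabla F\|_2\le C\|u\|_{H^1}$ for all $u$. Suppose that $|F|\ge\frac12$ and $|\nabla F_a|\le10$ off a set of volume $o(1)$. Then $(g,\Lambda F)$ is gapped for $\Lambda_0\le\Lambda\le C$.
\item Let two bubble sequences have conformal, uniformly equivalent metrics $g$ and $g'$. Suppose that $\frac12g\le g'\le2g$ and $|\Phi-\Phi'|\le\frac12$ off a set of volume $o(1)$. If one is essential, so is the other.
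\end{enumerate}
\end{lemma}

\begin{proof}
Off the exceptional set $S$ we have $V(g,\Lambda F)\ge0$. On it,
\[
\int_S|\nabla F|u^2\le C\|u\|_{H^1}\|u\|_{L^2(S)}=o(1)\|u\|_{H^1}^2 .
\]
This proves (1). For (2), write $g'=u^{p-2}g$. Apply (1) to the controlled metrics $(1-t+tu)^{p-2}g$ and the maps $(1-t)\chi\Phi+t\chi'\Phi'$, for $0\le t\le1$.
\end{proof}

\begin{proposition}[Improvement]\label{improve}
Take an essential bubble sequence of rate $\delta$ with $Y\ge Y_n-o(\delta^2)$. Then some normalized $g'\in[g]$ with $\|\rho_{g'}-\rho_g\|\to0$ has an essential $o(\delta)$-chart.
\end{proposition}

\begin{proof}
By Lemmas \ref{gauge} and \ref{gap}, we may assume that $g$ itself has the properties listed in Lemma \ref{gauge}. We will improve the chart without changing $g$ again. Put
\[
\cA(g)=\int(R_g-R_0)\,dv_g+2(n-1)(\vol(g)-\omega).
\]
As $\dot h$ is traceless, \eqref{vol} gives $\vol(g)-\omega=o(\delta)$. Expanding the inequality $\int R_g\ge Y\vol(g)^{1-2/n}$ then yields
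\begin{equation}\label{action}
\cA(g)\ge-o(\delta^2).
\end{equation}

\smallskip\noindent\emph{Step 1: subtracting a smooth tensor.}
Fix a smooth TT tensor $k$ on $S^n$. Put $g^k=g-\delta\hat k$ and $h^k=h-\delta\hat k$. Subtract the formulas \eqref{exp} for $g^k$ and $g$, and use $R'(k)=0$. For every $u$ this gives
\begin{multline*}
\Big|\int u(R_{g^k}-R_0)\,dv_{g^k}-\int u(R_g-R_0)\,dv_g\Big|\\
\le C(k)\,\delta\int(|h|+e+\delta)\big(|\nabla u|+(1+e)|u|\big).
\end{multline*}
Applying this to $u$ and to $u^2$, we obtain
\begin{equation}\label{small}
\|R_{g^k}-R_0\|_{H^{-1}}=o(\delta),\qquad\Big|\int(R_{g^k}-R_0)u^2\Big|\le o(1)\|u\|_{H^1}^2 .
\end{equation}
Up to a divergence, the integrand of $\cA$ in \eqref{exp} has no term linear in $h$. Taylor expansion and Lemma \ref{trans} give
\begin{equation}\label{second}
\cA(g^k)=\cA(g)+\delta^2\big(2\cS(\dot h,k)-\cS(k,k)\big)+o(\delta^2),
\end{equation}
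the Taylor remainder being $O(\delta\int|h|^2+e^2+\delta^2)$. Here $-\cS$ is the quadratic part of $\cA$ at $g_0$. On TT tensors, $\cS(k,k)=\frac14\int|\nabla k|^2+2|k|^2$; see \cite[Chapter 4]{Bes}.

\smallskip\noindent\emph{Step 2: a band containing the cone.}
Consider a metric $dr^2+g_r$ on $M\times I$ that is a product near the ends, and a map $H$ to $\RR^{n+1}$. Write a function $w$ as $v=w(dv_{g_r}/dv_{g^k})^{1/2}$. The scalar curvature of such a metric is $R_{g_r}-2\partial_r\tr A_r-(\tr A_r)^2-|A_r|^2$, where $A_r=\frac12\partial_rg_r$. Integrating by parts in $r$,
\[
\cQ(w)=\int\big(4\|\partial_rv\|_2^2+\cQ_r(v)\big)dr,
\]
where
\[
\cQ_r(v)=\int_M\Big(4|d_Mw|_{g_r}^2+\big(R_{g_r}-|A_r|^2+V-\fb\big)w^2\Big)dv_{g_r}.
\]
Norms of $v$ refer to $g^k$.

Put $\ell=\log(1/\delta)$ and $F=\chi\Phi$. Choose $\varrho(r)>0$ with $0\le\varrho'\le1$, equal to $r$ on $[\delta^3,2\ell]$, and constant for $r\le0$ and for $r\ge3\ell$. On $M\times[0,3\ell]$ take $g_r=\varrho^2g^k$ and $H=\varrho F$. By \eqref{holes} and \eqref{small}, and since $R_0-n\ge3$,
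\begin{equation}\label{slice}
\cQ_r(v)\ge\big(\varrho^{-2}+\varrho^2-6(n+1)\big)\|v\|_2^2 .
\end{equation}
The same bound holds for $\lambda(\varrho^2g^{tk},\varrho F)$, for any constants $0<\varrho\le3\ell$ and $0\le t\le1$. Note also the scaling rule $\lambda(\varrho^2g,\varrho F)=\varrho^{-2}\lambda(g,\varrho^2F)$.

It follows that the pair at $r=3\ell$ is joined through gapped pairs to $(g,\Lambda_0F)$, and hence to $(g_1,\Lambda\Psi)$. The pair at $r=0$ is joined, through $H=0$, to a constant map of norm $\Lambda$. Rescaling along the way, we may assume $\lambda\ge3$ on both paths. Attach the paths to the two ends, and traverse them so slowly that $\cQ_r(v)\ge\|v\|_2^2$ there.

Call the resulting band $U$, and let $Z$ be its double. Then $|H|=\Lambda$ on $\partial U$ and $\deg(H,U,0)\ne0$. For fixed $i$, we increase $\Lambda$ by prolonging the two paths radially. As $\Lambda\to\infty$ we have $|H|\le\Lambda$ and $|\nabla H_a|=O(\Lambda)$. So for any $\mu>0$, the conditions on $\Lambda$ in Propositions \ref{spec} and \ref{stab} can be met.

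\smallskip\noindent\emph{Step 3: a lower bound for $\cQ$.}
Choose functions of $r$ with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_1=1$ on $[\delta^2,\ell]$ and $\zeta_1$ is supported in $[\delta^3,2\ell]$. Using a logarithmic cutoff at the inner end, we arrange
\[
\Xi:=4(\zeta_1'^2+\zeta_2'^2)\le C\ell^{-2}\big(r^{-2}1_{[\delta^3,\delta^2]}+1_{[\ell,2\ell]}\big).
\]
The value of $\cQ$ on $v$ is the sum of the values of $\cQ-\Xi$ on $\zeta_1v$ and $\zeta_2v$. By Step 2, the second is at least $\|\zeta_2v\|_2^2$.

Over $M\setminus B$ in the conical region, $\fb\le C|h^k|^2$ and
\[
2\sum_a|\nabla H_a|\le(n+1)+|F|^2+|\nabla F|^2=2(n+1)-\tr h^k .
\]
So on $\zeta_1v$ the form $\cQ-\Xi$ is bounded below by that of $\mathcal L_0+\mathcal V$ on $L^2((0,\infty)\times M)$, where
\begin{align*}
\mathcal L_0&=-4\partial_r^2+r^{-2}\big(-4\Delta+n(n-2)\big)+r^2-2(n+1),\\
\mathcal V&=r^{-2}(R_{g^k}-R_0)-\Xi+1_{r\le2\ell}\big(\chi\tr h^k-C|h^k|^2-C\ell^2(1+e)1_B\big).
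\end{align*}
The operator $\mathcal L_0$ has ground state $v_0=c_0r^{n/2}\exp(-r^2/4)$, normalized in $L^2$, with eigenvalue $0$. By separation of variables and the Poincar\'e inequality, it has a uniform spectral gap. On $v_0^\perp$ it is therefore uniformly coercive for the norm
\[
\|v\|_\sharp^2=\int\big(\|\partial_rv\|_2^2+r^{-2}\|v\|_{H^1}^2+r^2\|v\|_2^2\big)dr .
\]
We use \eqref{holes}, \eqref{small}, the bound $\|h^k\|_{n/2}\le C\delta^{\min\{1,4/n\}}$, and \eqref{vol} for $g^k$. Together with $\langle r^{-2}v_0,v_0\rangle=1/(n-1)$, they give
\begin{align*}
|\langle\mathcal Vv,v\rangle|&\le o(1)\|v\|_\sharp^2,\\
|\langle\mathcal Vv_0,v\rangle|&\le\big(C\|h^k\|_2+o(\delta)\big)\|v\|_\sharp,\\
\langle\mathcal Vv_0,v_0\rangle&\ge\frac{\cA(g^k)}{(n-1)\vol(g^k)}-C\|h^k\|_2^2-o(\delta^2).
\end{align*}
Write $\zeta_1v=tv_0+v^\perp$ with $v^\perp\perp v_0$. Absorbing the cross term, we find on $U$
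\begin{equation}\label{coer}
\begin{gathered}
\cQ(w)\ge\nu t^2+C^{-1}\|v^\perp\|_\sharp^2+\|\zeta_2v\|_2^2,\\
\nu=\frac{\cA(g^k)}{(n-1)\vol(g^k)}-C\|h^k\|_2^2-o(\delta^2).
\end{gathered}
\end{equation}
The same holds on the other half of $Z$. The constants $C$ do not depend on $k$, because $g^k-g\to0$ uniformly. Neither $C$ nor $\nu$ depends on $\Lambda$.

\smallskip\noindent\emph{Step 4: the limit tensor vanishes.}
If $\nu>0$, then \eqref{coer} gives a positive lower bound for $\lambda$ on $Z$ that is independent of $\Lambda$. This contradicts Proposition \ref{spec}. So $\nu\le0$, and \eqref{action} and \eqref{second} give
\[
2\cS(\dot h,k)-\cS(k,k)\le C\|\dot h-k\|_2^2 .
\]
Letting $k\to\dot h$ in $H^1$, we obtain $\dot h=0$. Thus $\|h\|_2=o(\delta)$.

\smallskip\noindent\emph{Step 5: almost linear functions.}
Now take $k=0$. Then $\nu\ge-o(\delta^2)$, so Proposition \ref{stab} applies with $\mu=o(\delta^2)$. It gives functions $f_a$ and $w_a$ for $1\le a\le n+1$. Restrict each pair to a half of $Z$ that carries at least half of $\int w_a^2$. By \eqref{coer}, $\|v^\perp\|_\sharp=o(\delta)$ and $t\ge\frac12$. Hence, on $M\times[1,2]$, a bounded multiple $\chi_a$ of $w_a\exp(r^2/4)$ satisfies $\|\chi_a-1\|_{H^1}=o(\delta)$.

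By Fubini's theorem, this estimate and the integral estimates of Proposition \ref{stab} hold on some slice $r\in[1,2]$, for all $a$. On that slice put
\[
\chi_*=\prod_a\zeta(2-2\chi_a),\quad\Omega=\supp\chi_*,\quad\varphi=(f_a/r)_a,\quad\vartheta=(\partial_rf_a)_a .
\]
Then $\|1-\chi_*\|_{H^1}=o(\delta)$, and $\vartheta$ and $d\varphi$ are bounded on $\Omega$. The tangential and mixed parts of the Hessian on the cone are $r(\nabla^2\varphi+\vartheta g)$ and $d\vartheta-d\varphi$. These are $o(\delta)$ in $L^2(\Omega)$. Also $\vartheta-\Phi$ and $d\varphi-d\Phi$ are $o(\delta)$ in $L^2(\Omega\setminus B)$. Since $\vol(B)=o(\delta^2)$ and $\|h\|_2=o(\delta)$, the quantities
\[
|\vartheta|^2-1,\qquad\vartheta\cdot d\varphi,\qquad d\varphi\cdot d\varphi-g
\]
are $o(\delta)$ in $L^2(\Omega)$.

\smallskip\noindent\emph{Step 6: the new chart.}
Add constants to $\varphi$ so that each $\varphi_a-\vartheta_a$ has median zero on $M$. Let $\tau_a$ be its truncation to $[-1,1]$. Then $\chi_*\tau_a$ has median zero, and its gradient is $o(\delta)$ in $L^2$. The Poincar\'e inequality gives $\|\chi_*\tau_a\|_2=o(\delta)$. Therefore
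\[
\chi_0=\zeta(2-2\chi_*)\,\zeta(16|\varphi-\vartheta|^2)\,\zeta\big(16(|\vartheta|^2-1)^2\big)
\]
satisfies $\|1-\chi_0\|_{H^1}=o(\delta)$. On its support $\frac12<|\varphi|<2$, and
\[
\mathfrak e=|\nabla^2\varphi+\varphi g|+\big||\varphi|-1\big|+|\varphi\cdot d\varphi|+|d\varphi\cdot d\varphi-g|
\]
is $o(\delta)$ in $L^2$. Put $\Phi'=\varphi/|\varphi|$. Its error tensor is
\[
h'=g-|\varphi|^{-2}d\varphi\cdot d\varphi+|\varphi|^{-4}(\varphi\cdot d\varphi)^2,
\]
and differentiation gives $|h'|+|\nabla h'|\le C\mathfrak e$. Lemma \ref{cut} now produces an $o(\delta)$-chart. Since $\Phi'-\Phi\to0$ in measure, it is essential by Lemma \ref{gap}.
\end{proof}

\subsection{Concentrated metrics}
Here $(M,c)$ is fixed with $Y\ge Y_n/2$, and constants may depend on it. Choose $g_*\in c$ with positive scalar curvature. Let $\mathsf d^2$ be a smooth function on $M\times M$, positive off the diagonal and equal to the squared distance near it. Put
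\[
u_{y,s}=\Big(\frac{2s}{s^2+\mathsf d(y,\cdot)^2}\Big)^{\frac{n-2}2},\qquad E(y,s)=u_{y,s}^{p/2}\,\rho_{g_*}\in\mathscr H .
\]

\begin{lemma}[Charts near infinity]\label{tiny}
As $s\to0$, uniformly in $y$, the point $E(y,s)$ is within $O(s^{1/2})$ of $\rho_g$ for a normalized $g\in c$ with an essential $O(s^{1/2})$-chart. For $(x,t)$ in a compact subset of the upper half-space model of $\HH^{n+1}$,
\begin{equation}\label{end}
E(\exp_y(sx),st)=JP_{(x,t)}+O(s^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
Write $u=u_{y,s}$. In normal coordinates one computes $|L_{g_*}u-R_0u^{p-1}|\le Cu$ and $\|u\|_2\le Cs^{1/2}$. The Green's function of $L_{g_*}$ is comparable to $\mathsf d^{2-n}$, so $L_{g_*}^{-1}u^{p-1}$ is comparable to $u$.

On a small ball of fixed radius about $y$, let $\Phi$ be $s^{-1}\exp_y^{-1}$ followed by inverse stereographic projection. Let $\chi_0$ be a fixed cutoff in this ball. The error tensor of $u^{p-2}g_*$ is $u^{p-2}(g_*-g_{\mathrm{Eucl}})$. So Lemma \ref{regauge} applies with $\cE=O(s^{1/2})$. Formula \eqref{end} follows by comparing $\mathsf d$ with the Euclidean distance in these coordinates.

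Outside a smaller fixed ball, $\Phi$ is within $O(s)$ of a constant in $C^1(g_*)$. So its restriction to that ball extends to a map $\Psi:M\to S^n$ of degree $\pm1$ with $|d\Psi|_g\le C$. By Lemma \ref{gap}(1), we can pass through gapped pairs from $\Lambda_0\chi\Phi$ to $\Lambda_0\Psi$, and then increase $\Lambda$ until $V(g,\Lambda\Psi)>0$. Hence the chart is essential.
\end{proof}

\section{Einstein fillings}

Let $(M_i,c_i)$ be any sequence with $Y\to Y_n$. To prove Theorem \ref{A}, it suffices to find, along a subsequence, fillings whose curvatures tend to $-1$. If $Y=Y_n$, hyperbolic space is a filling by the theorem of Aubin and Schoen. So assume $Y<Y_n$. Choose $\delta\to0$ with $Y_n-Y=o(\delta^2)$, and put
\[
\cB=\{\rho_g:\ g\in c\text{ is normalized and has an essential $\delta$-chart}\}.
\]
This set is nonempty by Lemma \ref{tiny}. We rescale all inner products by a constant so that $\cM$ is isometric to $\HH^{n+1}$.

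\subsection{The space of almost round metrics}
The results of Section 3 apply to arbitrary sequences. They therefore give the following uniform statements, for each fixed $T$ and large $i$. Let $g,g'\in c$ be normalized metrics with $\eta$-charts, where $\eta=O(\delta)$.
\begin{enumerate}
\item[(a)] If $\dist(0,z)\le T$, then $JP_z$ is within $C_T\eta$ of the half-density of a normalized metric with a $C_T\eta$-chart (Lemma \ref{move}).
\item[(b)] If $\langle\rho_g,\rho_{g'}\rangle\ge1/T$, then $\dist(\rho_{g'},\cM_g)\le C_T\eta$ (Lemma \ref{compare}).
\item[(c)] There is $T_0(n)>0$ such that, if the chart of $g$ is essential and $\dist(0,z)\le T_0$, then $\dist(JP_z,\cB)=o(1)$.
\end{enumerate}
For (c), the moved chart is essential by Lemma \ref{gap}(2) when $T_0$ is small, and Proposition \ref{improve} applies to it.

Fix $r=r(n)$ much smaller than $T_0$ and than the radius of a tubular neighborhood of $\cM$. For $x$ within $r$ of $\cB$, define
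\[
\sq(x)=\inf\{\eta:\ \text{some normalized $g\in c$ with $\|\rho_g-x\|<2r$ has an $\eta$-chart}\}.
\]
Then $\sq\le\delta$.

\begin{lemma}\label{pos}
For fixed $i$, $\sq$ has a positive lower bound on every compact set.
\end{lemma}

\begin{proof}
Otherwise there is a bubble sequence $g_j=u_j^{p-2}g_*$ in the fixed class $c$ whose half-densities have a nonzero weak limit. Then $\int u_j^{p-1}dv_{g_*}\ge1/C$, and the Green's representation gives $u_j\ge1/C$. For smooth $f$, the functions $f/u_j$ are bounded, and bounded in $H^1(g_j)$. Their limit on $S^n$ in the sense of Lemma \ref{trans} has the same $L^p$ norm as $f$, and no greater energy. So $Y(M,c)\ge Y_n$, contrary to our assumption.
\end{proof}

\begin{proposition}[Almost hyperbolic filling]\label{X}
For large $i$ there is a complete smooth $(n+1)$-dimensional submanifold $X\subset\mathscr H$, at Hausdorff distance $o(1)$ from $\cB$, with the following properties.
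\begin{enumerate}
\item Its curvature differs from constant curvature $-1$ by $O(\sq^{1/2})$ in each $C^k$. All its pointed limits as $i\to\infty$ are $\HH^{n+1}$.
\item For fixed $T\ge1$ and large $i$, we have $\sq(x')\le C_T\sq(x)$ whenever $\dist_X(x,x')\le T$, and
\[
\avg_{|v|=T}\sq(\exp_xv)\le C_n\exp\Big(-\frac T{2n+2}\Big)\sq(x).
\]
\item Outside a compact set, $X$ is diffeomorphic to $M\times(0,s_0)$. There $\sq=O(s^{1/2})$, and the metric is $s^{-2}(ds^2+g_*)+O(s^{1/4})$ in each $C^k$. The constants in this item may depend on $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Take a maximal $r$-separated set $\{b_j\}\subset\cB$. For each $j$ choose a $2\sq(b_j)$-chart as in the definition of $\sq(b_j)$, and let $\cM_j$ be its copy of $\cM$. By (b) and (c), $\cM_j$ and $\cB$ are $o(1)$-close in the ball of radius $20r$ about $b_j$. In particular that ball contains a bounded number of points $b_l$.

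For these points, (a) shows that $\sq(b_l)$ is comparable to $\sq(b_j)$. Then (a) and (b) show that $\cM_l$ and $\cM_j$ are $O(\sq(b_j))$-close in the ball. All copies of $\cM$ have the same derivative bounds. By interpolation they are $O(\sq(b_j)^{1/2})$-close in each $C^k$, on a slightly smaller ball.

Let $\pi_j$ be the nearest point projection to $\cM_j$, and let $\Pi_j(x)$ be the orthogonal projection to the normal space at $\pi_j(x)$. Take a smooth partition of unity $\theta_j$ on the $r$-neighborhood of $\cB$, with uniform derivative bounds, subordinate to the balls of radius $3r$ about the $b_j$. Let $\Pi(x)$ be the spectral projection of $\sum\theta_j\Pi_j$ for the part of the spectrum near $1$. Put
\[
X=\Big\{x:\ \dist(x,\cB)<\tfrac r2,\quad\Pi(x)\sum_j\theta_j(x)\big(x-\pi_j(x)\big)=0\Big\}.
\]
Near $b_j$, applying $\Pi_j(x)$ gives an equivalent equation. It is an $O(\sq^{1/2})$ perturbation, in each $C^k$, of $x-\pi_j(x)=0$. By the implicit function theorem on the normal discs, $X$ is there a single normal graph over $\cM_j$, of size $O(\sq^{1/2})$ in each $C^k$. So $X$ is complete, and the Gauss equation gives the curvature bound. By (a), $\sq$ is comparable to $\sq(b_j)$ on this part of $X$.

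\emph{Large balls.} Let $x\in X$. By (a) and (b), there is a normalized $g$ with a $C_n\sq(x)$-chart and $\rho_g=x+o(1)$. By (b), the part of $X$ where $\langle\cdot,\rho_g\rangle$ exceeds a fixed positive constant lies within $o(1)$ of $\cM_g$. By interpolation it is $C^k$-close to $\cM_g$. Its projection to $\cM_g$ is injective, since $X$ is locally a single graph. As $X$ is complete, this projection is an almost isometry between balls of any fixed radius. This finishes (1). Item (2) follows from (a) and Proposition \ref{decay}.

\emph{The end.} Fix a large $i$. By Lemma \ref{tiny}, $E(y,s)$ approaches $\cB$ as $s\to0$, and $\sq=O(s^{1/2})$ near it. The map $E$ has bounded derivatives of every order with respect to $s^{-2}(ds^2+g_*)$. So \eqref{end} holds in each $C^k$ with error $O(s^{1/4})$. Composing $E$ with the nearest point projection to $X$ gives a local diffeomorphism $M\times(0,s_0]\to X$, with the stated expansion of the metric.

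This map is injective. Indeed, $E(y,s)$ and $E(y',s')$ are close only if $s'/s$ is close to $1$ and $\dist(y,y')/s$ is small, and in that range \eqref{end} applies. It is proper, because $E(y,s)$ tends weakly to zero as $s\to0$ while its norm does not.

It remains to show that a sequence $x_j$ leaving every compact subset of $X$ has a subsequence in this end. In this paragraph $o(1)$ refers to $i\to\infty$. Choose $u_j^{p/2}\rho_{g_*}\in\cB$ within $o(1)$ of $x_j$. The Yamabe quotient of $u_j$ is $Y+o(1)$. By concentration compactness \cite{Lio}, along a subsequence $u_j\to u$ weakly in $H^1$ and $u_j^p\to u^p+\sum\nu_l\delta_{y_l}$ as measures, with
\[
\|u\|_p^2+\sum\nu_l^{2/p}\le(1+o(1))\Big(\|u\|_p^p+\sum\nu_l\Big)^{2/p}.
\]
So either $u$ or a single atom carries all but $o(1)$ of the mass. In the first case the $x_j$ stay in a small ball of $\mathscr H$. Such a ball meets $X$ in a precompact set, which is a contradiction. In the second case, cut off $u_j$ in a small ball around the atom. The result is almost extremal for the Euclidean Sobolev inequality. By \cite{Lio} it is within $o(1)$ of an extremal in $L^p$, whose scale tends to zero with $j$. So $x_j$ is within $o(1)$ of some $E(y_j,s_j)$ with $s_j\to0$, and hence lies in the end.
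\end{proof}

We discard any compact components. Then $X$ is the interior of a compact connected manifold $\overline X$ with boundary $M$. Extend $s$ to a boundary defining function.

\subsection{Solving the Einstein equation}
Let $\mathcal P=\Delta_L+2n$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. We use two facts from \cite[Theorem C, Proposition D and Chapter 5]{Lee}.
\begin{enumerate}
\item[(L1)] On an asymptotically hyperbolic manifold, $\mathcal P:s^\mu C^{2,\alpha}\to s^\mu C^{0,\alpha}$ is Fredholm of index zero for $0<\mu<n$. Its kernel does not depend on $\mu$ in this range.
\item[(L2)] On $\HH^{n+1}$, $\mathcal P$ has a Green's kernel. At distance $T\ge1$, the kernel and its gradient are $O(\exp(-(n-\epsilon)T))$ for every $\epsilon>0$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{The weight.} Put
\[
\cW=\sq^{1/2}+\epsilon_is^{1/8}.
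\]
In the upper half-space, the average of $s^{1/8}$ over a sphere of radius $T$ is at most $C_n\exp(-T/8)$ times its value at the center. The same holds far out in the end of $X$, for all $T\le i$. By Lemma \ref{pos}, we can choose $\epsilon_i>0$ so small that the first term of $\cW$ dominates within distance $i$ of the remaining compact set, and $\sup\cW\to0$. By Proposition \ref{X}(2), for fixed $T\geq1$ and large $i$, $\cW$ varies by a factor at most $C_T$ on balls of radius $T$, and
\begin{equation}\label{mean}
\avg_{|v|=T}\cW(\exp_xv)\le C_n\exp\Big(-\frac T{4n+4}\Big)\cW(x).
\end{equation}
For each fixed $i$, $\cW$ is comparable to $s^{1/8}$.

Let $\mathsf S$ be the Schouten tensor of $g_*$. The metric $s^{-2}(ds^2+g_*-s^2\mathsf S)$ is Einstein up to an error $O(s^3)$. Glue it to the metric of $X$ across $\{s_1\le s\le2s_1\}$. For $s_1$ small, the change is far smaller than $\epsilon_is^{1/8}$ by Proposition \ref{X}(3). We obtain a smoothly conformally compact metric $\mathbf g$ with conformal infinity $c$ and
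\[
\Ric_{\mathbf g}+n\mathbf g=O(\cW)
\]
in each $C^k$, uniformly in $i$. The properties of $\cW$ and the description of pointed limits persist.

\emph{The linear estimate.} Put $\|h\|_{k,\alpha}=\sup_x\cW(x)^{-1}\|h\|_{C^{k,\alpha}(B_1(x))}$. We claim that
\begin{equation}\label{lin}
\|h\|_{2,\alpha}\le C\|\mathcal Ph\|_{0,\alpha}
\end{equation}
whenever the left side is finite, with $C$ independent of large $i$.

Otherwise there are $h_i$ with $\|h_i\|_{2,\alpha}=1$ and $\|\mathcal Ph_i\|_{0,\alpha}\to0$. By Schauder estimates, $|h_i(x_i)|\ge\cW(x_i)/C$ at some point $x_i$. The tensors $h_i/\cW(x_i)$ subconverge in $C^2_{\mathrm{loc}}$ to a solution of $\mathcal Ph=0$ on $\HH^{n+1}$ with $h(0)\ne0$. Green's formula on the ball of radius $T$, with (L2) and \eqref{mean}, gives
\[
|h(0)|\le C_\epsilon\exp(\epsilon T)\avg_{S_T}\big(|h|+|\nabla h|\big)\le C_\epsilon\exp\Big(\epsilon T-\frac T{4n+4}\Big).
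\]
Taking $\epsilon$ small and $T\to\infty$ gives a contradiction. This proves \eqref{lin}. By (L1), $\mathcal P$ is an isomorphism for every weight $0<\mu<n$.

\emph{The nonlinear equation.} We use the Bianchi gauge, as in \cite{Biq}. Let $\mathsf B(h)=-\dv_{\mathbf g}h+\frac12d\tr_{\mathbf g}h$, and let $\delta^*$ denote the symmetrized covariant derivative. Consider
\[
\mathcal N(h)=\Ric_{\mathbf g+h}+n(\mathbf g+h)+\delta^*_{\mathbf g+h}\mathsf B(h)=0 .
\]
We have $\|\mathcal N(0)\|_{0,\alpha}\le C$, and the linearization at $0$ is $\frac12\mathcal P$. On a ball of fixed radius for $\|\cdot\|_{2,\alpha}$, the remaining terms have Lipschitz constant $O(\sup\cW)=o(1)$. By \eqref{lin} and the contraction principle, there is a solution with $\|h\|_{2,\alpha}\le C$. It is smooth by elliptic regularity.

The curvatures of $g_+=\mathbf g+h$ tend uniformly to $-1$ as $i\to\infty$. By the Bianchi identity, $\mathsf B(h)$ lies in the kernel of $\nabla^*\nabla-\Ric_{g_+}$. It decays at infinity and $\Ric_{g_+}<0$, so it vanishes by the maximum principle. Hence $\Ric_{g_+}=-ng_+$.

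Finally, $\mathcal N(0)=O(s^3)$. If $h\in s^\mu C^{2,\alpha}$, then $\mathcal Ph\in s^{\min\{2\mu,3\}}C^{0,\alpha}$. Starting from $\mu=\frac18$ and inverting $\mathcal P$ repeatedly, we obtain $h\in s^{5/2}C^{2,\alpha}$. So $s^2g_+$ extends to a $C^2$ metric on $\overline X$ inducing $g_*$.
\end{proof}

\subsection{Simply connected case}

\begin{proof}[Proof of Theorem \ref{B}]
For small $s_0$, the domain $X_0=\{s\ge s_0\}$ is diffeomorphic to $\overline X$ and has strictly convex boundary for $g_+$. The universal cover of $X$ is a Hadamard manifold, and the preimage $\widetilde X_0$ of $X_0$ is a convex subset of it. Each geodesic ray from an interior point crosses $\partial\widetilde X_0$ at most once, and transversally. So radial projection $\partial\widetilde X_0\to S^n$ is an injective local diffeomorphism.

Since $M$ is simply connected, $\partial\widetilde X_0$ contains a compact copy of $M$, which must project onto $S^n$. Thus $\widetilde X_0$ is a compact star-shaped domain, diffeomorphic to the closed ball. The deck group is then finite. It acts freely on a Hadamard manifold, so it is trivial.
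\end{proof}

\end{document}
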